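\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fp}{\mathfrak{p}}
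\newcommand{\tpi}{\widetilde{\pi}}
\newcommand{\tP}{\widetilde{P}}
\DeclareMathOperator{\trdeg}{tr.deg}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title[Common zeros of Carlitz exponential polynomials]{On the common zeros of Carlitz exponential polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11G09, 11J93; Secondary 11G50}
\keywords{Carlitz module, exponential polynomials, Shapiro's conjecture, algebraic independence}

\begin{abstract}
We prove, unconditionally, the analogue of Shapiro's conjecture for the Carlitz exponential: two exponential polynomials with infinitely many common zeros have a common factor which vanishes at all but finitely many of them. The frequencies are arbitrary, and the coefficients may be arbitrary polynomials. As a consequence, we obtain a Skolem--Mahler--Lech theorem for the Carlitz module.
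\end{abstract}

\maketitle

\section{Introduction}

Fix a power $q$ of a prime $p$. Put $A:=\FF_q[\theta]$, $K:=\FF_q(\theta)$ and $K_\infty:=\FF_q((1/\theta))$, and write $\CC_\infty$ for the completed algebraic closure of $K_\infty$, with $|\theta|=q$. The \emph{Carlitz module} is the $\FF_q$-linear action $a\mapsto C_a$ of $A$ on $\GG_a$ determined by $C_\theta(X)=\theta X+X^q$. Its \emph{exponential} is the entire function
\[
e(z):=\sum_{j\geq 0}\frac{z^{q^j}}{D_j},\qquad D_j:=\prod_{0\leq i<j}(\theta^{q^j}-\theta^{q^i}).
\]
It is surjective, it satisfies $e(az)=C_a(e(z))$, and its kernel is $\tpi A$, where $\tpi$ is the Carlitz period.

In 1958, Shapiro \cite{Sh58} conjectured that two complex exponential polynomials with infinitely many common zeros are both multiples of a third one having infinitely many zeros. Van der Poorten and Tijdeman \cite{vdPT75} proved this when one of the two is a polynomial in a single exponential, by means of the Skolem--Mahler--Lech theorem. The general case is open. Assuming Schanuel's conjecture, it was proved by D'Aquino, Macintyre and Terzo \cite{DMT14} for constant coefficients, and recently by D'Aquino and Eterovi\'c \cite{DE26} for polynomial coefficients.

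Our purpose is to settle the corresponding problem for $e(z)$. Let $\cE$ be the $\CC_\infty$-algebra of entire functions generated by $z$ and the functions $e(\lambda z)$, $\lambda\in\CC_\infty$. We call its elements \emph{Carlitz exponential polynomials}. Finitely many frequencies $\lambda$ always generate a free $A$-module. Hence any two elements of $\cE$ can be written in the form used in our main result.

\begin{theorem}\label{T:main}
Let $\lambda_1,\dots,\lambda_r\in\CC_\infty$ be linearly independent over $K$, and let $F,G\in\CC_\infty[Z,X_1,\dots,X_r]$ be coprime. Then the functions
\[
F(z,e(\lambda_1z),\dots,e(\lambda_rz))\quad\text{and}\quad G(z,e(\lambda_1z),\dots,e(\lambda_rz))
\]
have only finitely many common zeros in $\CC_\infty$.
\end{theorem}

The analogue of Shapiro's conjecture follows at once.

\begin{corollary}\label{C:Shapiro}
If $f,g\in\cE$ have infinitely many common zeros, then some common divisor of $f$ and $g$ in $\cE$ vanishes at all but finitely many of them.
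\end{corollary}

The choice $g=e(\tpi z)$ leads to a theorem of Skolem--Mahler--Lech type.

\begin{corollary}\label{C:SML}
Let $\gamma_1,\dots,\gamma_r\in\CC_\infty$, and let $V\subseteq\Aff^{r+1}$ be a closed subvariety over $\CC_\infty$. Then
\[
\{a\in A\mid (a,C_a(\gamma_1),\dots,C_a(\gamma_r))\in V\}
\]
is the union of a finite set and finitely many cosets of non-zero ideals of $A$.
\end{corollary}

Since the frequencies and coefficients in Theorem~\ref{T:main} are arbitrary, its proof needs information about the values of $e$ at transcendental points. The required statement is the analogue of Schanuel's conjecture formulated by Denis (see \cite{De95,Pe17}). We prove it along the way.

\begin{theorem}\label{T:Sch}
If $u_1,\dots,u_n\in\CC_\infty$ are linearly independent over $K$, then
\[
\trdeg_K K(u_1,\dots,u_n,e(u_1),\dots,e(u_n))\geq n.
\]
\end{theorem}

\begin{remark}
Theorem~\ref{T:Sch} is due to Thiery \cite{Th95} when all $u_i$ are algebraic over $K$, and to Papanikolas \cite{Pa08} when all $e(u_i)$ are. A functional version was given by Kowalski \cite[Thm.~6.3]{Ko26}. When the equations of $V$ do not involve the first coordinate, Corollary~\ref{C:SML} is a Mordell--Lang statement of the kind proposed by Denis \cite{De92}. Ghioca and Tucker \cite{GT08} proved such statements for Drinfeld modules under additional hypotheses. Our methods depend on the Frobenius map, and they say nothing about the complex conjecture.
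\end{remark}

We now describe the proof. As in \cite{DMT14}, the Schanuel inequality is used to place infinitely many common zeros in a finite dimensional vector space, here over $K$. In characteristic zero one then applies the theory of linear equations in multiplicative groups of finite rank. We replace that theory by Theorem~\ref{T:indep}, which says that points of large height in a submodule of finite rank become algebraically independent in the limit, provided that their limiting directions are linearly independent over $K$. The reason is that, for $a$ of large degree, $C_a(\gamma)$ is close in height to a function on an Artin--Schreier tower, and the Galois group of this tower acts on it like an open group of scalars in $K_\infty^\times$.

For Theorem~\ref{T:Sch} we use the Frobenius difference equations of Anderson generating functions, as in \cite{ABP04,Pa08}. The auxiliary function comes from the fact that a finitely generated field of transcendence degree $d$ over $\overline{\FF}_q$ has degree $Q^d$ over its subfield of $Q$-th powers, for $Q$ a power of $q$. No Liouville inequality is available. We therefore work on an algebraic variety passing extremely close to the given point, in the spirit of Philippon's method \cite{Ph86}, and then show by a rigid analytic argument that this variety has to contain the point.

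The paper is arranged as follows. In \S\ref{S:prelim} we collect facts about submodules, Anderson generating functions and polynomial ideals. Theorem~\ref{T:Sch} is proved in \S\ref{S:Sch}. Points of large height are studied in \S\ref{S:height}, which is independent of \S\ref{S:Sch}. In \S\ref{S:main} we prove Theorem~\ref{T:main} and its corollaries.

\section{The Carlitz module}\label{S:prelim}

This section contains the background used later. By the \emph{locus} of a point over a field we mean the smallest closed subvariety over that field which contains it.

\subsection{Submodules of $\GG_a^r$}
A \emph{submodule} is a reduced connected algebraic subgroup of $\GG_a^r$ stable under every $C_a$. A vector $(a_i)\in A^r$ defines the \emph{form} $\sum C_{a_i}(X_i)$, and $\GL_r(A)$ acts on $\GG_a^r$ through such forms. Every submodule is carried to a coordinate subgroup by an element of $\GL_r(A)$ (see \cite[\S1]{Yu97}). Thus submodules correspond bijectively to direct summands of $A^r$, by taking the forms which vanish on them. We shall use Scanlon's theorem \cite{Sc02}: an irreducible subvariety of $\GG_a^r$ in which the torsion points of the Carlitz module are Zariski dense is a translate of a submodule.

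The next lemma is the counterpart of a result of Bombieri and Zannier \cite{BZ95} for tori.

\begin{lemma}\label{L:cosets}
For given $r$ and $d\geq1$, there is a finite set $\Sigma$ of submodules of $\GG_a^r$ with the following property. Let $Y\subseteq\GG_a^r$ be defined by equations of degree at most $d$, and suppose that $P+H\subseteq Y$ for a submodule $H$. Then $P+H'\subseteq Y$ for some $H'\in\Sigma$ containing $H$.
\end{lemma}

\begin{proof}
We may take $P=0$. Consider the space of polynomials of degree at most $d$ vanishing on $H$, and let $G$ be the group of translations preserving this space. Then $G$ is defined by equations of degree at most $d$, and $H\subseteq G\subseteq Y$. Put $G_i:=\bigcap_{\deg a\leq i}C_a^{-1}(G)$. For some $i\leq r$, the groups $G_i$ and $G_{i+1}$ have the same identity component $H'$. Since $\FF_qG_i\subseteq G_i$ and $C_\theta(G_{i+1})\subseteq G_i$, the group $H'$ is a submodule. We have $H\subseteq H'\subseteq Y$, and $\deg H'\leq(dq^r)^r$ by B\'ezout's inequality.

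Write $H'$ as the image of $\GG_a^s$ under the first $s$ columns of a matrix in $\GL_r(A)$. A non-zero $s\times s$ minor $\mu$ of these columns gives a coordinate projection $H'\to\GG_a^s$ of degree $|\mu|$, so $|\mu|\leq\deg H'$. The minors determine $H'$, and this leaves finitely many possibilities.
\end{proof}

\subsection{Anderson generating functions}
Let $\bC$ be a complete algebraically closed valued extension of $\CC_\infty$. For a power series $f$ over $\bC$, let $f^{(m)}$ be obtained by raising its coefficients to the power $q^m$. This \emph{twisting} extends to the fraction field of the Tate algebra $\bC\langle t\rangle$, where the fixed field of $f\mapsto f^{(1)}$ is $\FF_q(t)$. Indeed, the proof of \cite[Lem.~3.3.2]{Pa08} applies to any such $\bC$. For $u\in\bC$, the \emph{Anderson generating function}
\[
f_u(t):=\sum_{i\geq0}e\Big(\frac{u}{\theta^{i+1}}\Big)t^i=\sum_{j\geq0}\frac{u^{q^j}}{D_j(\theta^{q^j}-t)}
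\]
is meromorphic on $\bC$ and satisfies
\begin{equation}\label{E:AGF}
f_u^{(1)}=(t-\theta)f_u+e(u),\qquad f_{\theta u}=tf_u+e(u).
\end{equation}
When the $e(u_i)$ are algebraic, the following lemma amounts to the computation of a Galois group in \cite[\S6]{Pa08}. We give a direct proof in general, along the lines of the Kolchin--Ostrowski theorem.

\begin{lemma}\label{L:AGF}
If $u_1,\dots,u_n\in\bC$ are linearly independent over $K$, then $f_{u_1},\dots,f_{u_n}$ are algebraically independent over $\bC(t)$.
\end{lemma}

\begin{proof}
By \eqref{E:AGF}, the field $\bC(t,f_{u_1},\dots,f_{u_n})$ depends only on the $K$-span of the $u_i$. Enlarging this span, we may assume that $u_1=\tpi$. The function $\omega:=f_{\tpi}$ has infinitely many poles, so it is transcendental over $\bC(t)$. For $i\geq2$, put $g_i:=f_{u_i}/\omega$ and $\epsilon_i:=e(u_i)/((t-\theta)\omega)$. Then $g_i^{(1)}=g_i+\epsilon_i$.

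Suppose that $P(g)=0$ for a non-zero polynomial $P(Y)$ over $\bC(t,\omega)$. Choose $P$ monic, with the least possible leading monomial in the graded lexicographic order. Minimality gives $P^{(1)}(Y+\epsilon)=P(Y)$. Write $P(Y+Y')=\sum_\nu P_\nu(Y)Y'^\nu$. Each $P_\nu$ satisfies the same identity as $P$, so $P_\nu(g)$ is fixed by twisting and lies in $\FF_q(t)$. For $\nu\neq0$, minimality then shows that $P_\nu$ is this constant. Hence $P-P(0)$ is a non-zero additive polynomial $\sum_{i,l}a_{il}Y_i^{p^l}$ over $\FF_q(t)$.

The element $\rho:=-P(0)$ of $\bC(t,\omega)$ satisfies $\rho^{(1)}-\rho=\sum_{i,l}a_{il}\epsilon_i^{p^l}$. Expand it in $\bC(t)((1/\omega))$, where twisting acts term by term. Fix $l$ such that some $a_{il}\neq0$, and let $\rho_l\omega^{-p^l}$ be the corresponding term of $\rho$. Then $\sum_ia_{il}g_i^{p^l}-\rho_l\omega^{-p^l}$ is fixed by twisting. Multiplying by $\omega^{p^l}$, we find a non-trivial $\FF_q(t)$-linear combination of $f_{u_1}^{p^l},\dots,f_{u_n}^{p^l}$ which lies in $\bC(t)$.

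Decompose this relation along the basis $1,t,\dots,t^{p^l-1}$ of $\bC((t))$ over its $p^l$-th powers, and extract roots. We obtain $\sum b_i(t)f_{u_i}\in\bC(t)$ with $b_i\in\FF_q[t]$ not all zero. The residue at $t=\theta^{q^j}$, for large $j$, gives $\sum b_i(\theta)u_i=0$. This is a contradiction.
\end{proof}

\subsection{Degrees of ideals}\label{SS:ideals}
Consider a polynomial ring in $M$ variables over an algebraically closed field. Let $D\geq3$, and let $\fP$ be a prime ideal whose variety has dimension $d$ and degree at most $D$. Besides B\'ezout's inequality, we need the following facts.
\begin{itemize}
\item[(i)] The ideal $\fP$ is the radical of the ideal generated by its elements of degree at most $D$. Linear forms which are algebraically dependent modulo $\fP$ satisfy a relation of degree at most $D$ modulo $\fP$ (see \cite{He83}).
\item[(ii)] If $I$ is generated in degree at most $D$, then $(\sqrt I)^{D^{M+1}}\subseteq I$ (see \cite[Cor.~1.7]{Ko88}).
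\item[(iii)] Modulo $\fP$, the polynomials of degree at most $N$ span a space of dimension between $\binom{N+d}{d}$ and $D\binom{N+d}{d}$. The upper bound is the theorem of \cite{Ch89}.
\end{itemize}

\section{The transcendence degree of exponential values}\label{S:Sch}

This section is devoted to Theorem~\ref{T:Sch}. For $|\beta|<1$, put
\[
\Lambda(\beta;t):=\sum_{j\geq0}\beta^{q^j}\prod_{i=1}^j\Big(1-\frac{t}{\theta^{q^i}}\Big)^{-1},\qquad L(\beta):=\Lambda(\beta;\theta),\qquad \Pi(t):=\prod_{i\geq1}\Big(1-\frac{t}{\theta^{q^i}}\Big).
\]
The map $L$ is an additive isometry of the open unit disc. The series $\Lambda$ is the only solution of Gauss norm less than $1$ of
\begin{equation}\label{E:Lambda}
\Lambda^{(1)}=(1-t/\theta^q)(\Lambda-\beta).
\end{equation}
Choose $\xi$ with $\xi^{q-1}=-\theta$. The function $e$ is an isometric bijection of the disc $|u|<|\xi|^q$. If $u$ lies in this disc and $\beta=\xi^{-q}e(u)$, then \eqref{E:AGF} gives
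\begin{equation}\label{E:compare}
\Lambda(\beta;t)=\xi^{-q}(\theta-t)f_u(t),\qquad L(\beta)=\xi^{-q}u.
\end{equation}

Dividing the $u_i$ by a power of $\theta$ does not change the transcendence degree in Theorem~\ref{T:Sch}. We may therefore start with $\beta\in\CC_\infty^n$ such that $|\beta_i|\leq1/q$ and the elements $\eta_i:=L(\beta_i)$ are linearly independent over $K$. Put $\FF:=\overline{\FF}_q$, and let $\cX$ be the locus over $\FF$ of $(1/\theta,\beta,\eta)$ in the affine space with coordinates
\[
X=(U,B_1,\dots,B_n,W_1,\dots,W_n).
\]
We have to prove that $\dim\cX\geq n+1$. For the rigid geometry used below, see \cite{BGR84,Co99}.

\subsection{Passage to an isolated point}\label{SS:isolated}
Let $\cZ$ be the closed analytic subset of the polydisc $|b_i|\leq1/q$ defined by $(1/\theta,b,L(b))\in\cX$. Let $\cZ_1$ be an irreducible component through $\beta$, and put $\delta:=\dim\cZ_1$. With its reduced structure, $\cZ_1$ is defined and generically smooth over a finite extension $E$ of $K_\infty$. Enlarging $E$, choose a smooth point $b^0\in\cZ_1(E)$ on no other component. Let $\varpi$ be a uniformizer of $E$.

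After renumbering, $\cZ$ is a graph over the first $\delta$ coordinates in some polydisc about $b^0$. It is parametrized there by $\beta(z)\in E\langle z_1,\dots,z_\delta\rangle^n$, where
\[
\beta_j(z)=b_j^0+\varpi^\mu z_j\qquad(1\leq j\leq\delta)
\]
for a positive integer $\mu$. The functions $L(\beta_i(z))$ are linearly independent over $K$, because a relation between them would hold on all of $\cZ_1$.

Let $\bC$ be the completed algebraic closure of the fraction field of $\CC_\infty\langle z\rangle$ for the Gauss norm, and let $v$ be its valuation with $v(\varpi)=1$. From now on we replace $\beta$ by $\beta(z)\in\bC^n$, and we put $\eta:=L(\beta)$ and
\[
x:=(1/\theta,\beta,\eta)\in\cX(\bC).
\]
The coordinates of $x$ lie in $\varpi\,\FF[z][[\varpi]]$. The letter $c$ denotes positive constants depending only on the choices made so far. We record two properties.
\begin{itemize}
\item[(P1)] If $R$ is a non-zero polynomial over $\FF$, then $v(R(1/\theta,\beta_1,\dots,\beta_\delta))\leq c\deg R$.
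\item[(P2)] Let $Q$ be a power of $q$. If $h_a\in\FF[z_1^Q,\dots,z_\delta^Q]((\varpi))$ for $a\in\{0,\dots,Q-1\}^\delta$, then
\[
\min_av(h_a)\geq v\Big(\sum_a\beta_1^{a_1}\cdots\beta_\delta^{a_\delta}h_a\Big)-cQ.
\]
\end{itemize}
For (P1), consider the coefficient of a monomial of highest degree in $z$. For (P2), note that the monomials $\beta^a$ and $(\varpi^\mu z)^a$ differ by a matrix invertible over the integers of $E$, and that $v(\sum z^ah_a)=\min v(h_a)$.

Let $\cX_0\subseteq\cX_{\bC}$ be defined by $U=1/\theta$ and $B_j=\beta_j$ for $j\leq\delta$. By construction, $x$ is an isolated zero on $\cX_0$ of the analytic map
\[
\chi:=W-L(B).
\]
We can therefore fix an affinoid neighbourhood $\cU$ of $x$ in $\cX_0$ and a closed polydisc $\cD$ about $0$ such that
\begin{equation}\label{E:finite}
\chi:\cU\to\cD\ \text{ is finite},\qquad\chi^{-1}(0)=\{x\}.
\end{equation}
Indeed, take a closed ball about $x$ containing no other zero. By the Nullstellensatz, those of its points at which $\chi$ is small enough lie in a strictly smaller ball. Over a small $\cD$, the map $\chi$ is thus a proper map of affinoids, and hence finite.

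\subsection{Construction of the ideal $\fP$}
For $P\in\FF[X,t,Y_1,\dots,Y_n]$, put
\[
\tP(t):=P(x,t,\Lambda(\beta_1;t),\dots,\Lambda(\beta_n;t))\in\FF[z,t][[\varpi]],
\]
and let $w(P)\in[0,\infty]$ be the order of $\tP$ in $\varpi$. Let $\sigma$ be the endomorphism of $\FF[X,t,Y]$ which is the $q$-th power map on $\FF[X]$, fixes $t$, and sends $Y_i$ to $(1-tU^q)(Y_i-B_i)$. By \eqref{E:Lambda}, we have $\widetilde{\sigma P}=\tP^{(1)}$, and so $w(\sigma P)=qw(P)$.

\begin{lemma}\label{L:estimates}
Suppose that $P$ has degree at most $N\geq1$ in $(t,Y)$.
\begin{itemize}
\item[(i)] We have $v(\tP(\theta))\geq w(P)/2-cN$.
\item[(ii)] If $w(P)<\infty$ and $q^m\geq cN\log_2(w(P)+2)$, then $v(\tP^{(m)}(\theta))\leq q^mw(P)$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\nu:=v(1/\theta)$ and $j_0:=w(P)$. Each $\Lambda(\beta_i;t)$ is a power series in $t/\theta^q$ with integral coefficients. Hence the coefficient of $t^s$ in $\tP$ has valuation at least $\max(j_0,q\nu(s-N))$. Part (i) follows by treating the cases $\nu s\leq j_0/2$ and $\nu s>j_0/2$ separately.

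For (ii), note that $\Pi\Lambda(\beta_l;t)=\sum_j\beta_l^{q^j}\prod_{i>j}(1-t/\theta^{q^i})$. In this series and in $\Pi$, the coefficient of $t^s$ has valuation at least $2^s$ for $s\geq1$. Therefore
\[
\Pi^N\tP=\sum_{j\geq j_0}p_j\varpi^j,\qquad p_j\in\FF[z,t],\quad p_{j_0}\neq0,\quad\deg_tp_j\leq2N\log_2(j+2).
\]
Twist $m$ times and set $t=\theta$. Non-zero elements of $\FF[z]$ have valuation $0$ and $v(\theta)<0$, so the term with $j=j_0$ has valuation at most $q^mj_0$. The term with index $j>j_0$ has valuation at least $q^mj-2\nu N\log_2(j+2)$. This exceeds $q^mj_0$ as soon as $q^m>4\nu N\log_2(j_0+2)$. Finally, $\Pi^{(m)}(\theta)$ is a unit.
\end{proof}

Put $\kappa:=4n+6$.

\begin{proposition}\label{P:gap}
There are arbitrarily large integers $D$ for which one can find a real number $b$ with $1\leq b\leq2^D$ and a prime ideal $\fP\subset\FF[X,t,Y]$ of degree at most $D$ such that
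\begin{itemize}
\item[(a)] $w(P)\geq D^\kappa b$ for every $P\in\fP$;
\item[(b)] $w(P)\leq b$ for every $P\notin\fP$ of degree at most $D^\kappa$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $M$ be the number of variables. For an ideal $I$, let $w(I)$ be the minimum of $w$ on $I$. It can be computed on generators, and $w(IJ)=w(I)+w(J)$. Start with a large $D=D_0$, with $b=2^{D_0}$ and with $\fP=0$, so that (a) holds.

Suppose that (a) holds and that some $P$ violates (b). Let $I$ be generated by $P$ and the elements of $\fP$ of degree at most $D$. Then $w(I)\geq b$, so $I$ is a proper ideal. Put $D':=D^{\kappa+1}$. The ideal $I$ has at most $D'$ minimal primes. They have degree at most $D'$ and contain $\fP$ strictly. By \S\ref{SS:ideals}(ii), one of them, say $\fP'$, satisfies $w(\fP')\geq b/D'^{M+2}$. Thus (a) holds for $D'$, $\fP'$ and $b':=b/D'^{M+2+\kappa}$.

This process stops after at most $M$ steps. Altogether it divides $2^{D_0}$ by a bounded power of $D_0$, so $b$ remains at least $1$ if $D_0$ is large.
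\end{proof}

For the rest of the section we fix such $D$, $b$ and $\fP$, with $D$ sufficiently large. Let $\cX'$ be the variety of $\fp:=\fP\cap\FF[X]$. It has degree at most $D$. By (b), a fixed system of equations of $\cX$ lies in $\fp$, and so $\cX'\subseteq\cX$.

\begin{lemma}\label{L:vanish}
Let $x'=(1/\theta,\beta',\eta')\in\cX'(\bC)$. Then $(\sigma^mP)(x',\theta,\eta')=0$ for all $P\in\fP$ and $m\geq0$.
\end{lemma}

\begin{proof}
Let $P\in\fP$ have degree at most $D$. Then $\sigma P$ has degree at most $(q+2)D$ and $w(\sigma P)>b$, so $\sigma P\in\fP$. The polynomial $U^DP(X,1/U,W)$ has degree at most $2D$, and its value at $x$ is $\theta^{-D}\tP(\theta)$. By (a) and Lemma~\ref{L:estimates}(i), this value has valuation greater than $b$, so the polynomial lies in $\fp$. By \S\ref{SS:ideals}(i), it follows that $\sigma\fP\subseteq\fP$ and that $(x',\theta,\eta')$ is a zero of $\fP$.
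\end{proof}

Choose a subfamily $X_I$ of $X$ which is a transcendence basis modulo $\fp$. By (b), every non-zero $P\in\FF[X_I,t]$ of degree at most $D$ has $w(P)\leq b$, and so is not in $\fP$. Hence $X_I$ and $t$ are algebraically independent modulo $\fP$. The variety of $\fP$ therefore has dimension $\dim\cX'+1+g$ for an integer $g$ with $0\leq g\leq n$.

\begin{proposition}\label{P:count}
We have $\dim\cX'\geq\delta+g+1$.
\end{proposition}

\begin{proof}
Suppose that $d':=\dim\cX'\leq\delta+g$. Take a power $Q_0$ of $q$ with $D^4\leq Q_0<qD^4$, and put
\[
Q=q^m:=Q_0^{g+1},\qquad N:=D^2Q_0^g.
\]
Then $N^{g+1}\geq D^2Q^g$ and $D^2N\leq Q\leq cD^{\kappa-2}$.

Choose $T_0,\dots,T_g$ among $t,Y_1,\dots,Y_n$ so as to complete $X_I$ to a transcendence basis modulo $\fP$. In the space of polynomials in $X$ of degree at most $N$, let $\cV_0$ be a complement of the elements of $\fp$. Put
\[
\cV:=\bigoplus_{0\leq\nu_0,\dots,\nu_g<N}\cV_0\,T_0^{\nu_0}\cdots T_g^{\nu_g}.
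\]
Then $\cV\cap\fP=0$ and $\dim\cV\geq N^{g+1+d'}/d'!$. The substitution $t=1/U$, $Y=W$ turns $\sigma^mY_i$ into a polynomial in $X$ of degree at most $2Q$. So for $P\in\cV$,
\[
P^*:=U^N(\sigma^mP)(X,1/U,W)
\]
is a polynomial of degree at most $cQN$. Moreover $P^*(x)=\theta^{-N}\tP^{(m)}(\theta)$, and this belongs to $\FF[z_1^Q,\dots,z_\delta^Q]((\varpi))$.

Consider the map
\[
(P_a)_a\longmapsto\sum_aB_1^{a_1}\cdots B_\delta^{a_\delta}P_a^*\bmod\fp,\qquad P_a\in\cV,\quad a\in\{0,\dots,Q-1\}^\delta.
\]
It is semilinear for an automorphism of $\FF$. Its source has dimension at least $D^2Q^{\delta+g}N^{d'}/d'!$. Its image has dimension at most $cD(QN)^{d'}$ by \S\ref{SS:ideals}(iii). Hence some non-zero $(P_a)$ lies in the kernel. By (a) and (P2),
\[
v(\tP_a^{(m)}(\theta))\geq D^\kappa b-cQ>Qb\qquad\text{for all }a.
\]
On the other hand, if $P_a\neq0$, then $w(P_a)\leq b\leq2^D$ by (b). Since $Q\geq D^2N$, Lemma~\ref{L:estimates}(ii) gives $v(\tP_a^{(m)}(\theta))\leq Qb$. This is a contradiction.
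\end{proof}

\subsection{The proof of Theorem~\ref{T:Sch}}
By (a) and (P1), the variables $U,B_1,\dots,B_\delta$ are algebraically independent modulo $\fp$. Their values at $x$ are algebraically independent over $\FF$ as well. So $\cX_0':=\cX'_{\bC}\cap\cX_0$ is the geometric generic fibre of $\cX'\to\Aff^{\delta+1}$. By Proposition~\ref{P:count}, it has pure dimension $s\geq g$. An element of $\FF[X]\setminus\fp$ vanishes on none of its components.

\begin{lemma}\label{L:near}
There is a point $x'\in\cX_0'\cap\cU$ with $v(\chi(x'))\geq D^2$.
\end{lemma}

\begin{proof}
Choose linear forms $l=(l_1,\dots,l_s)$ over $\FF$ defining a finite map $\cX_0'\to\Aff^s$, and let $x_i$ be the points above $l(x)$. Since $\FF$ is infinite, there is a linear form $l_0$ over $\FF$ with $v(l_0(x-x_i))=v(x-x_i)$ for all $i$. Let $R\in\fp$ be the irreducible relation between $U,B_1,\dots,B_\delta,l,l_0$. It has degree at most $D$. By finiteness, its leading coefficient with respect to $l_0$ lies in $\FF[U,B_1,\dots,B_\delta]$. When the other arguments are evaluated at $x$, its roots are among the $l_0(x_i)$. Thus (a) and (P1) give
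\[
D^\kappa\leq v(R(x))\leq cD+D\max\big(0,\max_iv(x-x_i)\big).
\]
Hence $v(x-x_i)\geq D^2$ for some $i$. As $D$ is large, $x_i$ lies in $\cU$. Since $L$ is an additive isometry, $v(\chi(x_i))\geq D^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Sch}]
By Proposition~\ref{P:count}, it suffices to show that $g=n$. Suppose that $g<n$. For each set $J$ of $g+1$ indices, there is a non-zero $P_J\in\fP\cap\FF[X_I,t,Y_J]$ of degree at most $D$. Let $\cY$ be an irreducible component of $\cX_0'\cap\cU$ through the point given by Lemma~\ref{L:near}.

\emph{Step 1. There are non-zero $R_J\in\FF_q[t,Y_J]$ of degree at most $D$ such that $R_J(\theta,\Pi(\theta)\chi)=0$ on $\cY$.}
Choose $x'=(1/\theta,\beta',\eta')\in\cY$ with $P_J(x',t,Y)\neq0$. Scale this polynomial to have Gauss norm $1$. Modulo the maximal ideal, it then equals $\sum_{i=1}^k\epsilon_iR_i$, where the $R_i\in\FF_q[t,Y_J]$ are non-zero of degree at most $D$ and the $\epsilon_i\in\bC$ have $\FF_q$-linearly independent residues. By \eqref{E:Lambda},
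\[
(\sigma^mY)(x',\theta,\eta')=\Lambda^{(m)}(\beta';\theta)+\chi(x')\prod_{i=1}^m(1-\theta^{1-q^i}).
\]
Lemma~\ref{L:vanish} therefore shows that, for some $\rho<1$,
\[
\Big|\sum_{i=1}^k\epsilon_i^{q^m}R_i(\theta,\Pi(\theta)\chi(x'))\Big|=O(\rho^{q^m})\qquad(m\to\infty).
\]
Apply this to $k$ consecutive values of $m$. The Moore determinant of the $\epsilon_i$ is a unit, so letting $m\to\infty$ gives $R_1(\theta,\Pi(\theta)\chi(x'))=0$. The same $\epsilon_i$ and $R_i$ serve for all points of $\cY$ near $x'$. As $\cY$ is irreducible, we may take $R_J:=R_1$.

\emph{Step 2. The point $x$ lies on $\cY$.}
By \eqref{E:finite}, the image $\chi(\cY)$ is an irreducible closed analytic subset of $\cD$ of dimension $s\geq g$, and we must show that it contains $0$. If it does not, then $\max_i|\chi_i|$ attains a positive minimum on the affinoid $\cY$. Write this minimum as $|\epsilon|$ with $\epsilon\in\bC$. We have $v(\epsilon)\geq D^2$. The set
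\[
\cC:=\{y\mid\max_i|y_i|\leq1,\ \epsilon y\in\Pi(\theta)\chi(\cY)\}
\]
is a non-empty closed analytic subset of the unit polydisc, of dimension $s$. The reductions of its points form a closed subset $\overline{\cC}$ of affine space over the residue field, also of dimension $s$ (see \cite[\S\S6.3, 7.1.5]{BGR84}). By the choice of $\epsilon$, we have $0\notin\overline{\cC}$.

Each non-zero homogeneous part of $R_J(\theta,Y)$ has Gauss norm between $1$ and $q^D$, while $|\epsilon|<q^{-D}$. So the part of lowest degree dominates in $R_J(\theta,\epsilon Y)$. It follows that, for each $J$, a non-zero homogeneous polynomial in $Y_J$ vanishes on $\overline{\cC}$. Thus $\overline{\cC}$ lies in a cone of dimension at most $g$. Since $s\geq g$, it contains an irreducible component of this cone, and hence contains $0$. This contradiction proves Step~2.

\emph{Step 3.} We may now apply Lemma~\ref{L:vanish} to $x$ itself. It gives $\tP_J^{(m)}(\theta)=0$ for all $m$, so $\tP_J=0$ by Lemma~\ref{L:estimates}(ii). By (b), the non-zero coefficients of $P_J$ in $\FF[X_I]$ do not vanish at $x$. The series $\Lambda(\beta_i;t)$ are therefore algebraically dependent over $\bC(t)$. In view of \eqref{E:compare}, this contradicts Lemma~\ref{L:AGF}.
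\end{proof}

\section{Points of large height}\label{S:height}

We now study sequences of points in a submodule of $\CC_\infty$ of finite rank. Fix a non-principal ultrafilter on the positive integers, and write $[x_j]$ for the class of a sequence in an ultrapower.

\subsection{Asymptotic heights}\label{SS:asymptotic}
Let $\Omega$ be the algebraic closure of a function field in one variable over some constant field, and let $h$ be its logarithmic Weil height. The height of a tuple will mean the sum of the heights of its entries. Given real numbers $N_j\geq1$, put
\[
h^*([x_j]):=\lim h(x_j)/N_j,
\]
the limit being taken along the ultrafilter. Let $\Omega^*$ be the set of elements of the ultrapower with $h^*<\infty$, and let $k$ be the set of those with $h^*=0$. The usual height inequalities show that both are algebraically closed fields and that $h^*(x^m)=|m|h^*(x)$. They also show that
\begin{equation}\label{E:height}
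h^*(P_1(x)/P_0(x))\leq\sum_id_i\,h^*(x_i)
\end{equation}
whenever $P_0,P_1$ are polynomials over $k$ of degree at most $d_i$ in the $i$-th variable and $P_0(x)\neq0$.

The next lemma is an elementary form of Siu's bigness criterion. The one after it is a weak form of the existential closedness theorem of Ben Yaacov and Hrushovski \cite{BH22}. We include proofs of both.

\begin{lemma}\label{L:Siu}
Let $l_1,\dots,l_g\in\Omega^*$ be algebraically independent over $k$, and let $\Theta\in\Omega^*\setminus k$. Suppose that $R(l,\Theta)=0$, where $R$ is irreducible over $k$, of total degree $b$ in the first $g$ variables and of degree $a$ in the last. Then $a\,h^*(\Theta)\leq gb\,h^*(l)$.
\end{lemma}

\begin{proof}
Let $N$ be large, and put $M:=\lceil gbN/a\rceil$. Let $\cV_m$ be the space of polynomials of total degree at most $M$ in the first $g$ variables and of degree less than $m$ in the last. Evaluation at $(l,\Theta)$ is injective on $\cV_a$. Counting multiples of $R$, we see that the image of $\cV_{N+a}$ has dimension at most
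\[
(N+a)\binom{M+g}{g}-N\binom{M-b+g}{g}\leq\Big(a+\frac{Nbg}{M+g}\Big)\binom{M+g}{g}<2\dim\cV_a.
\]
Hence $\Theta^NP_0(l,\Theta)=P_1(l,\Theta)$ for some $P_0,P_1\in\cV_a$ with $P_0\neq0$. By \eqref{E:height}, we have $Nh^*(\Theta)\leq Mh^*(l)+ah^*(\Theta)$. Now let $N\to\infty$.
\end{proof}

Fix $\Theta\in\Omega^*$ with $h^*(\Theta)=1$, and let $\cK$ be the algebraic closure of $k(\Theta)$ in $\Omega^*$. For $l\in\cK\setminus k$, the case $g=1$ of Lemma~\ref{L:Siu}, applied in both directions, gives
\[
h^*(l)=[k(l,\Theta):k(l)]\,/\,[k(l,\Theta):k(\Theta)].
\]
Thus $h^*$ restricts to the Weil height of $\cK$ over the constant field $k$. In particular, it is invariant under $\Aut(\cK/k(\Theta))$.

\begin{lemma}\label{L:transfer}
Let $G\in k[X_1,\dots,X_s]$ vanish at $x\in(\Omega^*)^s$, and let $\varphi\in\cK^s$. Then $G$ has a zero $y\in\cK^s$ with $h^*(y-\varphi)\leq s^3h^*(x-\varphi)$.
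\end{lemma}

\begin{proof}
Put $\eta:=x-\varphi$. If $\Theta$ is transcendental over $k(\eta)$, then $\cK$ and $k(\eta)$ are linearly disjoint over $k$. In that case $G(\varphi+\eta')=0$ for every $k$-point $\eta'$ of the locus of $\eta$, and we are done.

Otherwise, let $g:=\trdeg_kk(\eta)$. Projective Noether normalization provides $k$-linear combinations $l_1,\dots,l_g$ of the $\eta_i$ such that each $\eta_i$ satisfies a monic equation over $k[l]$ whose total degree equals its degree in $\eta_i$. Take $R$, $a$ and $b$ as in Lemma~\ref{L:Siu}. Choose $\mathbf{c}\in k^g$ such that $R(T\mathbf{c},\Theta)$ has degree $b$ in $T$. By Gauss's lemma, the heights of its $b$ roots add up to at most $a$. So one root $\rho\in\cK$ satisfies
\[
h^*(\rho)\leq a/b\leq g\,h^*(l)\leq s^2h^*(\eta).
\]
The $k(\Theta)$-homomorphism $k(\Theta)[l]\to\cK$ with $l\mapsto\rho\mathbf{c}$ extends to the integral extension $\cK[\eta]$. After composing with an element of $\Aut(\cK/k(\Theta))$, which replaces $\rho$ by a conjugate, we may assume that the extension fixes $\cK$. Let $\eta'$ be the image of $\eta$. Then $G(\varphi+\eta')=0$. The monic equations give $|\eta_i'|\leq\max(1,|\rho|)$ at every place of $\cK$ over $k$. Hence $h^*(\eta')\leq s\,h^*(\rho)$, and we take $y:=\varphi+\eta'$.
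\end{proof}

\subsection{The Galois group of an Artin--Schreier tower}
We keep the notation above and assume that $K\subseteq k$. The following is a standard property of Lang torsors.

\begin{lemma}\label{L:Lang}
Suppose that $\Psi\in1+T\cK[[T]]$ satisfies
\begin{equation}\label{E:Psi}
(1-\Theta^qT)\Psi^{(1)}=(1-\theta T)\Psi,
\end{equation}
and let $\cK_0$ be a finite extension of $k(\Theta)$ in $\cK$. Then, for every sufficiently large $m$, there is $\sigma_m\in\Aut(\cK/\cK_0)$ with $\sigma_m\Psi=(1+T^m)\Psi$.
\end{lemma}

\begin{proof}
The rule $\sigma\mapsto\sigma\Psi/\Psi$ is a continuous homomorphism from $\Aut(\cK/k(\Theta))$ to $1+T\FF_q[[T]]$. It suffices to prove that it is surjective, since the image of $\Aut(\cK/\cK_0)$ is then open.

Choose $\Psi_0\in1+Tk[[T]]$ with $\Psi_0^{(1)}=(1-\theta T)\Psi_0$. The series $\Phi:=\Psi_0/\Psi$ satisfies $\Phi^{(1)}=(1-XT)\Phi$, where $X:=\Theta^q$. Its coefficients modulo $T^N$ generate an abelian extension of $\FF_q(X)$ which is unramified over the affine line. The Frobenius element of a prime with roots $\zeta_i$ multiplies $\Phi$ by $\prod_i(1-\zeta_iT)$. These products generate $1+T\FF_q[[T]]$ modulo $T^N$, so the Galois group is the full group. The prime $X$ splits completely, so there is no extension of constants. The group is therefore unchanged over $k(X)$, and over its purely inseparable extension $k(\Theta)$.
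\end{proof}

\subsection{Algebraic independence in the limit}\label{SS:indep}
Let $\fB\subset\CC_\infty$ be a finite dimensional $K$-subspace containing $\tpi$. Let $\Omega$ be the algebraic closure of $K(\fB,e(\fB))$ in $\CC_\infty$. It has finite transcendence degree over $K$. Taking as constants the field generated over $\FF_q$ by a transcendence basis of $\Omega/K$, we view $\Omega$ as in \S\ref{SS:asymptotic}, with $h(\theta)=1$. Put
\[
\fB_\infty:=(\fB/K\tpi)\otimes_KK_\infty.
\]
Fix $b_1,\dots,b_d\in\fB$ giving a basis of $\fB/K\tpi$, and put $\gamma_l:=e(b_l)$.

The canonical height $\widehat h(x):=\lim q^{-m}h(C_{\theta^m}(x))$ differs from $h$ by a bounded function. It is subadditive and satisfies $\widehat h(C_a(x))=|a|\widehat h(x)$. Hence $\|u\|:=\widehat h(e(u))$ induces a continuous seminorm on $\fB_\infty$.

This seminorm is a norm. To see this, we use Baker's theorem \cite{Ba09}: a non-isotrivial rational map of degree at least $2$ over a function field has only finitely many rational points of sufficiently small canonical height. The map $C_\theta$ is not isotrivial, because its multiplier at $0$ is $\theta$. So only finitely many points of the lattice $\bigoplus Ab_l$ have small seminorm. This lattice is cocompact in $\fB_\infty$, so infinitely many of its points lie within any given distance of any given $K_\infty$-line. The seminorm therefore vanishes on no line.

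Now fix positive integers $n_j\to\infty$, and form $\Omega^*$ and $k$ with $N_j:=q^{n_j}$. Note that $\Omega\subseteq k$. If $u_j\in\fB$ and $\theta^{-n_j}u_j\to\bv$ in $\fB_\infty$, then
\begin{equation}\label{E:norm}
h^*([e(u_j)])=\|\bv\|.
\end{equation}
Consequently, the class $\bx(\bv)$ of $[e(u_j)]$ in the additive group $\Omega^*/k$ depends only on $\bv$. The map $\bx$ is $A$-linear for the Carlitz action on $\Omega^*/k$.

\begin{theorem}\label{T:indep}
For $1\leq i\leq s$, let $(u_{ij})_j$ be a sequence in $\fB$ such that $\theta^{-n_j}u_{ij}\to\bv_i$ in $\fB_\infty$. If $\bv_1,\dots,\bv_s$ are linearly independent over $K$, then the elements $x_i:=[e(u_{ij})]$ are algebraically independent over $k$.
\end{theorem}

\begin{proof}
For $\alpha\in\FF_q[[T]]^d$, put $\bv(\alpha):=\sum_l\alpha_l(1/\theta)b_l\in\fB_\infty$. Adding a constant to the $n_j$ changes neither $\Omega^*$ nor $k$. We may therefore assume that $\bv_i=\bv(\alpha^i)$ for suitable vectors $\alpha^i$.

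\emph{Step 1. Approximation by elements of $\cK$.}
Put $\Psi_n:=\prod_{i=0}^n(1-\theta^{q^i}T)^{-1}$. For $\gamma\in\Omega$, the series $\Phi:=\sum_mC_{\theta^m}(\gamma)T^m$ satisfies $(1-\theta T)\Phi=\gamma+T\Phi^{(1)}$, and so $\Phi=\sum_i\gamma^{q^i}T^i\Psi_i$. Write $[T^m]$ for the coefficient of $T^m$. If $a$ is the polynomial part of $\theta^n\alpha_l(1/\theta)$, then
\begin{equation}\label{E:expand}
C_a(\gamma)=[T^n](\alpha_l\Phi)=\sum_{m=0}^n\gamma^{q^{n-m}}\,[T^m](\alpha_l\Psi_{n-m}).
\end{equation}
The $m$-th term has height at most $(h(\gamma)+m)q^{n-m}$.

Define $\Theta:=[\theta^{q^{n_j}}]$ and $\Gamma_l:=[\gamma_l^{q^{n_j}}]$, and define $\Psi:=[\Psi_{n_j}]$ coefficient by coefficient. Then $h^*(\Theta)=1$. Let $\cK$ be as in \S\ref{SS:asymptotic}. Twisting an algebraic relation between $\gamma_l$ and $\theta$ with constant coefficients shows that $\Gamma_l\in\cK$. The series $\Psi$ satisfies \eqref{E:Psi}, so its coefficients lie in $\cK$ too. For $S\geq1$, put
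\[
\varphi_S(\alpha):=\sum_{l=1}^d\sum_{m=0}^S\Gamma_l^{q^{-m}}\,[T^m]\Big(\alpha_l\Psi\prod_{i=0}^{m-1}(1-\Theta^{q^{-i}}T)\Big)\in\cK.
\]
These are the terms of \eqref{E:expand} with $m\leq S$. Estimating the remaining terms, we obtain
\begin{equation}\label{E:approx}
h^*\big(\bx(\bv(\alpha))-\varphi_S(\alpha)\big)=O(Sq^{-S}).
\end{equation}
Apply Lemma~\ref{L:Lang} with $\cK_0:=k(\Theta,\Gamma_1,\dots,\Gamma_d)$. For all large $m$, it gives
\begin{equation}\label{E:Galois}
\sigma_m\varphi_S(\alpha)=\varphi_S((1+T^m)\alpha).
\end{equation}

\emph{Step 2. A point on which the Galois group acts by scalars.}
Suppose that $G(x_1,\dots,x_s)=0$ for a non-zero polynomial $G$ over $k$. By Lemma~\ref{L:transfer} and \eqref{E:approx}, there are zeros $y_S\in\cK^s$ of $G$ such that $h^*(y_{S,i}-\varphi_S(\alpha^i))\to0$ as $S\to\infty$. We have $\theta^m\bv((1+T^m)\alpha)=(\theta^m+1)\bv(\alpha)$, and $\sigma_m$ preserves the height on $\cK$. So \eqref{E:approx} and \eqref{E:Galois} yield
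\[
h^*\big(C_{\theta^m}(\sigma_my_S)-C_{\theta^m+1}(y_S)\big)\to0\qquad(S\to\infty).
\]
By \eqref{E:norm}, we also have $h^*(\sum_iC_{a_i}(y_{S,i}))\to\|\sum_ia_i\bv_i\|>0$ for every non-zero $(a_i)\in A^s$.

Apply the construction of \S\ref{SS:asymptotic} a second time, now to $\cK$ and with $N_S:=1$. This gives fields $\cK^*\supseteq k'\supseteq k$, and each $\sigma_m$ acts on $\cK^*$ with $\sigma_mk'=k'$. The point $y:=[y_S]\in(\cK^*)^s$ satisfies $G(y)=0$ and
\begin{gather}
C_{\theta^m}(\sigma_my)-C_{\theta^m+1}(y)\in k'^s\quad\text{for all large }m,\label{E:scalar}\\
\textstyle\sum_iC_{a_i}(y_i)\notin k'\quad\text{for all non-zero }(a_i)\in A^s.\label{E:free}
\end{gather}

\emph{Step 3. The locus of $y$ is a translate of a submodule.}
Let $V$ be the locus of $y$ over $k'$. Its dimension $g$ is less than $s$. We may assume that $y_1,\dots,y_g$ is a transcendence basis of $k'(y)/k'$, and we put $\Delta:=[k'(y):k'(y_1,\dots,y_g)]$. Let $m$ be large, and put $a:=\theta^m$ and $w:=\sigma_my-y$. By \eqref{E:scalar},
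\[
C_a(w)\equiv y,\qquad C_{a+1}(w)\equiv\sigma_my\pmod{k'^s}.
\]
The field $k'(w)$ has degree at least $q^{mg}$ over $k'(\sigma_my_1,\dots,\sigma_my_g)$, whereas $k'(\sigma_my)$ has degree $\Delta$ over it. The extension $k'(w)/k'(\sigma_my)$ is Galois, and its group acts by $w\mapsto w+\zeta$ with $C_{a+1}(\zeta)=0$. Such an automorphism sends $y$ to $y+C_a(\zeta)=y-\zeta$. Hence the stabilizer of $V$ contains at least $q^{mg}/\Delta$ points killed by $\theta^m+1$.

Let $H$ be the identity component of the Zariski closure of the group of torsion points in this stabilizer. By Scanlon's theorem, $H$ is a submodule. The closure therefore contains $O(q^{m\dim H})$ points killed by $\theta^m+1$. Letting $m\to\infty$, we get $\dim H\geq g$, so $V$ is a translate of $H$. Since $g<s$, some non-zero form vanishes on $H$. This contradicts \eqref{E:free}.
\end{proof}

\section{The proof of the main result}\label{S:main}

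We first use Theorem~\ref{T:Sch} to confine the common zeros, and then apply Theorem~\ref{T:indep} to them. The choice of $\fB$ below is the usual predimension argument from the model theory of exponential fields (see \cite{Zi05}).

\begin{proof}[Proof of Theorem~\ref{T:main}]
The variety $V\subseteq\Aff^1\times\GG_a^r$ defined by $F=G=0$ has dimension at most $r-1$. So all but finitely many of its fibres $V_z\subseteq\GG_a^r$ have dimension at most $r-2$, and we may assume that $r\geq2$. Suppose that there are infinitely many common zeros. A non-zero entire function has finitely many zeros in each disc. We can therefore choose distinct common zeros $z_j$ with $|z_j|\to\infty$ and $\dim V_{z_j}\leq r-2$. Put $P_j:=(e(\lambda_1z_j),\dots,e(\lambda_rz_j))$.

\emph{Step 1. Each $P_j$ lies on a coset contained in $V_{z_j}$.}
For a finite dimensional $K$-subspace $\fB\subset\CC_\infty$, the integer
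\[
\trdeg_KK(\fB,e(\fB))-\dim_K\fB
\]
is non-negative by Theorem~\ref{T:Sch}. Among the subspaces containing $\tpi$, the $\lambda_i$ and the coefficients of $F$ and $G$, choose $\fB$ so that this integer is minimal. Let $\Omega$ be as in \S\ref{SS:indep}.

Let $s_j$ be the dimension of the $K$-span of $\lambda_1z_j,\dots,\lambda_rz_j$ modulo $\fB$. The choice of $\fB$ gives
\[
s_j\leq\trdeg_\Omega\Omega(z_j,P_j)\leq\dim V<r.
\]
The direct summand
\[
M_j:=\{(a_i)\in A^r\mid(a_1\lambda_1+\dots+a_r\lambda_r)z_j\in\fB\}
\]
of $A^r$ has rank $r-s_j>0$. Hence $z_j\in\Omega$, and so $\trdeg_\Omega\Omega(P_j)\geq s_j$. Let $H_j$ be the submodule defined by the forms in $M_j$. These forms take values in $e(\fB)$ at $P_j$. Thus $P_j+H_j$ is an irreducible variety of dimension $s_j$ defined over $\Omega$. It must be the locus of $P_j$ over $\Omega$, and therefore $P_j+H_j\subseteq V_{z_j}$.

\emph{Step 2. The zeros lie in a finite dimensional space.}
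By Lemma~\ref{L:cosets}, after passing to a subsequence, there is one submodule $H$ such that $H_j\subseteq H$ and $P_j+H\subseteq V_{z_j}$ for all $j$. Apply an element of $\GL_r(A)$ to the $\lambda_i$ and to $V$ so that $H=0\times\GG_a^{r-m}$. Then $m\geq2$. The first $m$ coordinate forms belong to $M_j$, so every $z_j$ lies in the finite dimensional $K$-space
\[
E:=\{z\in\CC_\infty\mid\lambda_1z,\dots,\lambda_mz\in\fB\}.
\]
Let $V'\subseteq\Aff^1\times\GG_a^m$ be the set of points whose product with $\GG_a^{r-m}$ lies in $V$. It is closed, defined over $\Omega$, and of dimension at most $m-1$. It contains the points $(z_j,e(\lambda_1z_j),\dots,e(\lambda_mz_j))$.

\emph{Step 3. The limiting directions.}
Give $E\otimes_KK_\infty$ the maximum norm with respect to a basis of $E$, and let $q^{n_j}$ be the norm of $z_j$. Then $|z_j|=O(q^{n_j})$, so $n_j\to\infty$. By compactness, we may assume that $\theta^{-n_j}z_j$ tends to some $\zeta\neq0$.

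For non-zero $\mu\in K\lambda_1+\dots+K\lambda_m$, multiplication by $\mu$ induces a map $E\otimes K_\infty\to\fB_\infty$ with kernel $(E\cap K\tpi/\mu)\otimes K_\infty$. For two $K$-linearly independent values of $\mu$, these kernels meet only in $0$. So the $K$-linear map $\mu\mapsto\mu\zeta\in\fB_\infty$ has a kernel of dimension at most $1$. After applying an element of $\GL_m(A)$, we may assume that $\lambda_2\zeta,\dots,\lambda_m\zeta$ are linearly independent over $K$, and that $\lambda_1\zeta$ is either independent of them or zero.

\emph{Step 4. The contradiction.}
Form $\Omega^*$ and $k$ as in \S\ref{SS:indep}. In the ultrapower of $\Omega$, put $z^*:=[z_j]$ and $x_i:=[e(\lambda_iz_j)]$. By Step~2,
\begin{equation}\label{E:final}
\trdeg_\Omega\Omega(z^*,x_1,\dots,x_m)\leq m-1.
\end{equation}
Theorem~\ref{T:indep} thus excludes the first alternative of Step~3, and so $\lambda_1\zeta=0$. It also shows that $x_2,\dots,x_m$ are algebraically independent over $k$. By \eqref{E:norm}, we have $x_1\in k$. Now \eqref{E:final} forces $x_1\in\Omega$.

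This means that $e(\lambda_1z_j)$ is constant for $j$ in a set belonging to the ultrafilter. Fix $j_0$ in this set. For every $j$ in the set, $z_j=z_{j_0}+a_j\tpi/\lambda_1$ with $a_j\in A$ and $|a_j|=O(q^{n_j})$. Hence $h(z_j)=O(n_j)$, and so $z^*\in k$. The $z_j$ are distinct, so $z^*$ is transcendental over $\Omega$. Therefore $z^*,x_2,\dots,x_m$ are algebraically independent over $\Omega$, which contradicts \eqref{E:final}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:Shapiro}]
We may assume that $f$ and $g$ are not both zero. Choose a basis $\lambda_1,\dots,\lambda_r$ of the $A$-module generated by their frequencies. Then $f$ and $g$ are given by polynomials $F$ and $G$ in $z$ and the $e(\lambda_iz)$. Let $R:=\gcd(F,G)$. A common zero at which the function given by $R$ does not vanish is a common zero of the functions given by $F/R$ and $G/R$. By Theorem~\ref{T:main}, there are finitely many such points.
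\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:SML}]
Sets of the required form are closed under finite intersections, so we may assume that $V$ is defined by one polynomial $F_0$. Write $\gamma_i=e(u_i)$. The set in question consists of the common zeros of
\[
f(z):=F_0(z,e(u_1z),\dots,e(u_rz))\quad\text{and}\quad g(z):=e(\tpi z).
\]
In the preceding proof, choose the basis so that $\tpi=b\lambda_1$ with $b\in A$. Then $G=C_b(X_1)$. Up to a constant, $R$ is a product of factors $X_1-\zeta$ with $C_b(\zeta)=0$. The zero set of each function $e(\lambda_1z)-\zeta$ is a coset of $bA$ in $A$, and the result follows.
\end{proof}

\end{document}
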